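\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\SL}{SL}

\title[Equilibria in nonlinear elasticity]{Lack of regularity and uniqueness for weak solutions of the equilibrium equations of rubber elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

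\begin{document}

\begin{abstract}
We consider the equilibrium equations of incompressible neo-Hookean, Mooney--Rivlin and Ogden materials. By convex integration we prove that every volume preserving $C^1$ deformation is a uniform limit of bi-Lipschitz weak solutions that have the same boundary values, are traction free, and are nowhere $C^1$. Nowhere $C^1$ Lipschitz equilibria are also found for a compressible neo-Hookean material.
\end{abstract}

\maketitle

\section{Introduction}

An incompressible hyperelastic body occupying a bounded open set $\Omega\subset\R^d$, $d\ge2$, is in equilibrium when its deformation $u$ and its pressure $q$ satisfy
\begin{equation}\label{EL}
\dv\big(DW(Du)-q\cof Du\big)=0,\qquad \det Du=1 .
\end{equation}
We take the stored energy from Ogden's family \cite{Ogden},
\begin{equation}\label{ogden}
W(F)=\sum_{k=1}^N\frac{m_k}{|\alpha_k|}\tr\big((FF^T)^{\alpha_k/2}\big),
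\end{equation}
where $m_k>0$, $|\alpha_k|\ge1$ and $p:=\max_k|\alpha_k|>1$. The single exponent $2$ gives the neo-Hookean energy $\frac{m_1}2|F|^2$, and the exponents $\pm2$ give the Mooney--Rivlin energy. All these energies are frame indifferent, isotropic and polyconvex. They are strictly convex along rank-one lines in $\{\det F=1\}$.

A Lipschitz map $u$ with $\det Du=1$ a.e., together with $q\in L^1(\Omega)$, is a \emph{weak solution} of \eqref{EL} if
\begin{equation}\label{weak}
\int_\Omega\big(DW(Du)-q\cof Du\big):D\zeta\,dx=0
\end{equation}
for all $\zeta\in C_c^\infty(\Omega;\R^d)$. It is \emph{traction free} if \eqref{weak} holds for all $\zeta\in C^\infty(\R^d;\R^d)$.

This paper answers in the negative the question whether Lipschitz weak solutions of \eqref{EL} must be partially regular. For every energy \eqref{ogden} and every $d\ge2$, we prove that each volume preserving $C^1$ embedding $u_0$ of $\overline\Omega$ is a uniform limit of bi-Lipschitz, traction free weak solutions that agree with $u_0$ on $\partial\Omega$ and are $C^1$ on no open set (Theorem \ref{main}). The pressure lies in $L^r$ for all $r<\infty$. In particular, an unloaded body has infinitely many equilibria that differ from the identity only in a given ball. We also obtain nowhere $C^1$, injective, Lipschitz equilibria for the compressible energy $\frac12|F|^2-\log\det F$ under strong compression (Theorem \ref{compressible}).

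Minimizers of polyconvex energies exist under suitable growth conditions by the work of Ball \cite{Ball77}. The regularity and uniqueness of equilibria are among the problems surveyed in \cite{Ball02}. Smooth equilibria with affine boundary values on star-shaped domains are unique, see \cite{KS} and, for the incompressible case, \cite{ST}. In the plane, Bauman, Owen and Phillips \cite{BOP91,BOP92} found maximum principles and a priori estimates for sufficiently regular solutions. Evans and Gariepy \cite{EG} proved partial regularity for nondegenerate Lipschitz area preserving minimizers. Bevan \cite{Bevan} studied a Lipschitz neo-Hookean equilibrium that is singular at one point and covers its image twice.

The closest earlier results are those of M\"uller and \v Sver\'ak \cite{MS03} and Sz\'ekelyhidi \cite{Sz}. They constructed nowhere $C^1$ Lipschitz critical points of a strongly quasiconvex and of a strongly polyconvex integral, respectively; see \cite{MaS} for higher dimensions. Their integrands are designed for the purpose, without regard to frame indifference or invertibility. The same is true of the singular minimizer $\R^2\to\R^6$ in \cite{GT3}. For natural integrands, recent results have gone in the direction of regularity. Examples are the two-dimensional area \cite{HMT}, strictly convex functions of the determinant \cite{GT1}, and stationary points of conformally invariant energies \cite{GT2}. To our knowledge, no nowhere regular equilibrium was known for any of the standard polyconvex models of elasticity.

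Our starting point is the treatment of the porous media equation by C\'ordoba, Faraco and Gancedo \cite{CFG}, which builds on Tartar's framework \cite{Tartar} and on De Lellis and Sz\'ekelyhidi \cite{DS}. Two ideas are taken from \cite{CFG}. The first is to avoid computing the hull of the constraint set $K$. One fixes a state, finds the points of $K$ that are joined to it by a wave, and assembles configurations of $T4$ type from these rays. The second is to start from a state with a nonzero constant flux, which the conservation law does not see.

Here the flux is the Cauchy stress. The degenerate $T4$ configurations of \cite{CFG} do not exist for \eqref{EL} (Proposition \ref{nostar}), so we follow the rays one after another and regard their normals as controls. The new observation is that this control system becomes controllable when the constant stress is very large. The rays then end in very strong shears, which are taken with a very small volume fraction. Such a shear produces a normal stress much larger than its shear stress (the Poynting effect). This lets us change the mean strain and the mean stress independently.

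Section 2 describes the strategy. Section 3 puts \eqref{EL} in the Tartar framework and gives the wave cone and the potentials. The geometric part of the proof is in Section 4 and the analytic part in Section 5. Section 6 deals with the compressible material.

\section{General strategy and notation}

\textbf{Tartar framework:} We work in the deformed body. The unknowns are the gradient $X$ of the inverse deformation and the traceless part $\sigma$ of the Cauchy stress. They satisfy linear equations and a pointwise constraint $z=(X,\sigma)\in K$. Removing the pressure in this way is standard for the Euler equations \cite{DS,CS}.

\textbf{Rays:} For each state $z$ and each unit vector $n$, exactly one point $L_n(z)\in K$ is joined to $z$ by a plane wave with normal $n$. Prolonging the segment from $L_n(z)$ beyond $z$ writes $z$ as an average of $L_n(z)$ and a new state. We call the passage to this new state a \emph{step}.

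\textbf{Trapping set:} We look for a bounded open set $\cG$ such that from every point of $\overline\cG$ some step leads into $\cG$. The segments from $\cG$ to $K$ then form an open set in which convex integration can be carried out.

\textbf{Notation:} $\SL$ is the set of $d\times d$ matrices with determinant one. $\mathbb S$ and $\mathbb S_0$ are the symmetric and the traceless symmetric matrices, and $A^\circ$ is the traceless part of $A$. We write $(a\otimes n)y=(n\cdot y)a$. The letter $n$ always denotes a unit vector. The oscillation of a measurable function on a ball is the diameter of its essential range there.

\section{Incompressible elasticity}

\subsection{The equations in the Tartar framework}

Set
\[
T(F)=DW(F)F^T=\sum_k\sign(\alpha_k)\,m_k\,(FF^T)^{\alpha_k/2}\in\mathbb S ,
\]
and
\[
\cZ=\SL\times\mathbb S_0,\qquad K=\{(X,T(X^{-1})^\circ):X\in\SL\}.
\]
Topological notions for sets of states are relative to $\cZ$.

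\begin{Prop}\label{tartar}
Let $u:\overline\Omega\to\overline{\Omega'}$ be bi-Lipschitz with $\det Du=1$ a.e., and let $\psi=u^{-1}$. Suppose that $\sigma\in L^r(\Omega';\mathbb S)$ and $(D\psi,\sigma^\circ)\in K$ a.e. Then there is $q\in L^r(\Omega)$ with $\sigma\circ u=T(Du)-qI$, and for all $\zeta\in C^\infty(\R^d;\R^d)$
\[
\int_\Omega\big(DW(Du)-q\cof Du\big):D\zeta\,dx=\int_{\Omega'}\sigma:D(\zeta\circ\psi)\,dy .
\]
If $\dv\sigma=0$ in $\Omega'$, then $(u,q)$ is a weak solution. If the extension of $\sigma$ by zero is divergence free in $\R^d$, the solution is traction free.
\end{Prop}

\begin{proof}
Put $q=\frac1d\tr(T(Du)-\sigma\circ u)$. Then $DW(Du)-q\cof Du=(\sigma\circ u)Du^{-T}$, and the identity is a change of variables. The Lipschitz map $\zeta\circ\psi$ is an admissible test function for $\dv\sigma=0$, by extension and mollification.
\end{proof}

\subsection{The wave cone}

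Two states $z_\pm=(X_\pm,\sigma_\pm)\in\cZ$ are \emph{$n$-connected} if
\[
X_+-X_-=b\otimes n\ \text{ for some }b\in\R^d,\qquad(\sigma_+-\sigma_-)n\in\R n .
\]
We then call $[z_-,z_+]$ a \emph{$\Lambda$-segment}. The determinant is affine on rank-one lines. Hence the whole line through $z_\pm$ lies in $\cZ$, and $X^{-1}b\perp n$ for every $X$ on it.

\begin{lemma}\label{rays}
For $z=(X,\sigma)\in\cZ$ there is exactly one point $L_n(z)\in K$ that is $n$-connected to $z$. With $F=X^{-1}$, it is
\[
L_n(z)=\big(X(I-a\otimes n),\;T((I+a\otimes n)F)^\circ\big),
\]
where $a$ minimizes $W((I+a\otimes n)F)-a\cdot\sigma n$ over $n^\perp$. It depends continuously on $(z,n)$.
\end{lemma}

\begin{proof}
The first component of a state $n$-connected to $z$ is $X(I-a\otimes n)$ with $a\perp n$. Its inverse is $F_a=(I+a\otimes n)F$. Both $F_a$ and $F_a^{-1}$ are injective affine functions of $a\in n^\perp$.

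Each term of \eqref{ogden} is a positive multiple of the $|\alpha_k|$-th power of the Schatten $|\alpha_k|$-norm of $F$ or of $F^{-1}$. So $a\mapsto W(F_a)$ is strictly convex on $n^\perp$, and it grows like $|a|^p$. For $v\perp n$ we have $(v\otimes n)F=(v\otimes n)F_a$, so its derivative in the direction $v$ is $v\cdot T(F_a)n$. Therefore $(T(F_a)^\circ-\sigma)n\in\R n$ exactly when $a$ is the minimizer. Continuity follows from uniqueness and coercivity.
\end{proof}

For $s>-1$ define
\[
\Phi_{n,s}(z)=z+s\,(z-L_n(z)).
\]
By uniqueness, $L_n(\Phi_{n,s}(z))=L_n(z)$. Thus $\Phi_{n,s}$ is a homeomorphism of $\cZ$, with inverse $\Phi_{n,s'}$ where $(1+s)(1+s')=1$. The steps are the maps $\Phi_{n,s}$ with $s>0$.

\subsection{Potentials}

Let $v\perp n$, and let $A\in\mathbb S$ satisfy $An=0$. For $\varphi\in C_c^\infty(\R^d)$ put
\begin{align*}
w[\varphi]&=(n\cdot\nabla\varphi)\,v-(v\cdot\nabla\varphi)\,n,\\
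\tau[\varphi]&=(n\cdot D^2\varphi\,n)A+(A:D^2\varphi)\,n\otimes n-(AD^2\varphi\,n)\otimes n-n\otimes(AD^2\varphi\,n).
\end{align*}
Then $\tau[\varphi]$ is symmetric. Since derivatives commute, $\dv w[\varphi]=0$ and $\dv\tau[\varphi]=0$.

\subsection{Plane waves with potentials}

We keep the determinant constraint by composing with the flow of $w[\varphi]$. For related devices see \cite{MS99,EPP}.

\begin{lemma}\label{waves}
Let $v,A$ be as above. Let $\chi\in C_c^\infty(\R^d)$, and let $h$ be smooth and periodic with mean zero. Then there are smooth volume preserving diffeomorphisms $\gamma_j$ and smooth symmetric divergence free fields $\tau_j$, with $\gamma_j=\mathrm{id}$ and $\tau_j=0$ outside the support of $\chi$, such that uniformly in $y$
\begin{gather*}
\gamma_j(y)=y+O(1/j),\qquad D\gamma_j(y)=I+\chi(y)h(jn\cdot y)\,v\otimes n+O(1/j),\\
\tau_j(y)=\chi(y)h(jn\cdot y)\,A+O(1/j).
\end{gather*}
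\end{lemma}

\begin{proof}
Let $H$ be periodic with $H''=h$, and let $\varphi_j=j^{-2}\chi(y)H(jn\cdot y)$. Then $D^2\varphi_j=\chi h\,n\otimes n+O(1/j)$, so $\tau_j=\tau[\varphi_j]$ has the stated form.

The field $w_j=w[\varphi_j]$ satisfies
\[
w_j=O(j^{-1}),\qquad n\cdot w_j=O(j^{-2}),\qquad Dw_j=\chi h\,v\otimes n+O(1/j).
\]
Along its flow, for times in $[0,1]$, both $y$ and $jn\cdot y$ change by $O(1/j)$. Hence $Dw_j$ stays within $O(1/j)$ of its initial value. Since $(v\otimes n)^2=0$, the time one map $\gamma_j$ has the stated gradient.
\end{proof}

\section{The construction}

\subsection{Geometric setup}

We study the steps when the stress is large. For $\lambda>1$ let $D_\lambda(X,\Sigma)=(X,\lambda^{p-1}\Sigma)$. Put
\[
c_\pm=\sum_{k:\ \alpha_k=\pm p}m_k ,
\]
so that $c_++c_->0$. For $F=X^{-1}$ and $b\in\R^d$ define
\begin{align*}
E_n(b)&=\tfrac1p\big(c_+|F^Tn|^p|b|^p+c_-|Xb|^p\big),\\
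M_n(b)&=c_+|F^Tn|^p|b|^{p-2}\,b\otimes b-c_-|Xb|^p\,n\otimes n .
\end{align*}
Both are continuous and positively $p$-homogeneous in $b$, and $E_n$ is $C^1$ and strictly convex. For $\e>0$ define the \emph{limit step}
\[
\Psi_{n,\e}(X,\Sigma)=\big(X(I+\e b\otimes n),\ \Sigma-\e M_n(b)^\circ\big),
\]
where $b$ minimizes $E_n(b)-b\cdot\Sigma n$ over $n^\perp$. This map is continuous on $\cZ$, and it fixes every state with $\Sigma=0$.

\begin{lemma}\label{limit}
As $\lambda\to\infty$, $D_\lambda^{-1}\circ\Phi_{n,\e/\lambda}\circ D_\lambda\to\Psi_{n,\e}$ locally uniformly on $\cZ$.
\end{lemma}

\begin{proof}
For $b\perp n$ let $F_\lambda=(I+\lambda b\otimes n)F$. Locally uniformly in $(F,b)$,
\[
\lambda^{-2}F_\lambda F_\lambda^T\to|F^Tn|^2\,b\otimes b,\qquad
\lambda^{-2}(F_\lambda F_\lambda^T)^{-1}\to|Xb|^2\,n\otimes n .
\]
Positive powers are continuous on positive semidefinite matrices. Therefore
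\[
\lambda^{-p}W(F_\lambda)\to E_n(b),\qquad\lambda^{-p}T(F_\lambda)\to M_n(b).
\]

For the state $D_\lambda(X,\Sigma)$, write the vector of Lemma \ref{rays} as $a=\lambda b_\lambda$. Then $b_\lambda$ minimizes $\lambda^{-p}W(F_\lambda)-b\cdot\Sigma n$ over $n^\perp$. These functions are uniformly coercive and their limit is strictly convex. So $b_\lambda$ converges, locally uniformly in $(X,\Sigma)$, to the vector $b$ in the definition of $\Psi_{n,\e}$. Finally, the rescaled step equals
\[
\Big(X(I+\e b_\lambda\otimes n),\ \big(1+\tfrac\e\lambda\big)\Sigma-\e\lambda^{-p}\,T((I+\lambda b_\lambda\otimes n)F)^\circ\Big). \qedhere
\]
\end{proof}

\begin{Def}
We write $z\leadsto z'$ if every neighbourhood of $z'$ can be reached from $z$ by a finite, nonempty sequence of limit steps.
\end{Def}

The set $\{z':z\leadsto z'\}$ is closed. The relation is transitive because the steps are continuous. Passing to such closures is a familiar device in control theory \cite{Jurdjevic}. We call a symmetric matrix \emph{simple} if its eigenvalues are distinct.

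\begin{lemma}\label{strain}
If $\Sigma$ is simple, then $(X,\Sigma)\leadsto(X',\Sigma)$ for all $X,X'\in\SL$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_d$ be orthonormal eigenvectors of $\Sigma$, with eigenvalues $\kappa_1,\dots,\kappa_d$. Fix $i$ and $v\perp e_i$. Let $f\in e_i^\perp$ be the gradient at $v$ of the restriction of $E_{e_i}$ to $e_i^\perp$. Since $\Sigma$ is simple, there is $\omega\perp e_i$ with $(\Sigma-\kappa_iI)\omega=f$. For $\delta>0$ set
\[
n_\delta=\frac{e_i+\delta\omega}{|e_i+\delta\omega|},\qquad\text{so that}\qquad
\Sigma n_\delta=\kappa_in_\delta+\frac{\delta f}{|e_i+\delta\omega|}.
\]
By homogeneity, the vector $b$ associated with $n_\delta$ is $\delta^{1/(p-1)}v_\delta$, where $v_\delta$ minimizes
\[
E_{n_\delta}(v')-\frac{v'\cdot f}{|e_i+\delta\omega|}\qquad\text{over }v'\in n_\delta^\perp .
\]
By the choice of $f$, $v_\delta\to v$ as $\delta\to0$. Take $\e=\delta^{-1/(p-1)}$. Then
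\[
\Psi_{n_\delta,\e}(X,\Sigma)=\big(X(I+v_\delta\otimes n_\delta),\ \Sigma-\delta M_{n_\delta}(v_\delta)^\circ\big)\longrightarrow\big(X(I+v\otimes e_i),\Sigma\big).
\]
The matrices $I+s\,e_j\otimes e_i$ with $s\in\R$ and $j\ne i$ generate $\SL$, so transitivity concludes the proof.
\end{proof}

\begin{lemma}\label{stress}
Let $\mathbb B\subset\mathbb S_0$ be a closed ball with centre $\Sigma_*$ that consists of simple matrices. Then $z\leadsto(I,\Sigma_*)$ for every $z\in\SL\times\mathbb B$.
\end{lemma}

\begin{proof}
The set $\{\Sigma\in\mathbb B:z\leadsto(I,\Sigma)\}$ is compact, and it is nonempty by Lemma \ref{strain}. Let $\Sigma$ be a point of this set closest to $\Sigma_*$. Suppose that $A=\Sigma-\Sigma_*\neq0$.

Let $e_1,\dots,e_d$ be orthonormal eigenvectors of $\Sigma$. Consider an orthonormal pair $t,n$ in a plane $\mathrm{span}(e_i,e_j)$, with $n$ not an eigenvector. We may choose the sign of $t$ so that $t\cdot\Sigma n>0$. At $X=I$ the function $E_n$ is radial, so the vector $b$ is a positive multiple of $t$. Varying $\e$ and then using Lemma \ref{strain}, we get for all small $c>0$
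\[
(I,\Sigma)\leadsto(I,\Sigma-c\,N_{t,n}^\circ),\qquad N_{t,n}=c_+\,t\otimes t-c_-\,n\otimes n .
\]
The minimality of $|A|$ now forces $A:N_{t,n}\le0$. By continuity this holds for all orthonormal pairs in all the planes $\mathrm{span}(e_i,e_j)$.

In such a plane,
\[
A:N_{t,n}+A:N_{n,t}=(c_+-c_-)(A_{ii}+A_{jj}),
\]
where $A_{ii}=e_i\cdot Ae_i$. These nonpositive numbers add up over $i<j$ to $(c_+-c_-)(d-1)\tr A=0$. Hence $A:N_{t,n}=A:N_{n,t}=0$ for every pair. Subtracting gives
\[
(c_++c_-)\,(t\cdot At-n\cdot An)=0 .
\]
So the quadratic form of $A$ is radial in each coordinate plane, and $A$ is a multiple of $I$. As $A$ is traceless, $A=0$, a contradiction.
\end{proof}

\begin{Prop}\label{trap}
Let $\cC_0\subset\cZ$ be compact. There are a bounded open set $\cG\subset\cZ$ and $e=(0,\sigma_*)$, $\sigma_*\in\mathbb S_0\setminus\{0\}$, such that:
\begin{itemize}
\item[i)] $\overline\cG\cap K=\emptyset$;
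\item[ii)] for each $z\in\overline\cG$ there are $n$ and $s>0$ with $\Phi_{n,s}(z)\in\cG$;
\item[iii)] $\cC_0\pm e\subset\cG$.
\end{itemize}
\end{Prop}

\begin{proof}
Take $\mathbb B$ and $\Sigma_*$ as in Lemma \ref{stress}. Take a compact set $Q\subset\SL$ that contains the first components of $\cC_0$ and has $I$ in its interior. Put $\cC=Q\times(\mathbb B\cup-\mathbb B)$.

By Lemma \ref{stress}, each $z\in\cC$ starts a chain $z=z_0,z_1,\dots,z_m$ with $m\ge1$, where $z_i=\Psi_i(z_{i-1})$ for a limit step $\Psi_i$, and $z_m\in\mathrm{int}\,\cC$. No $z_i$ lies in $\{\Sigma=0\}$, because such states are fixed. Let $O_m=\mathrm{int}\,\cC$. Going backwards, choose bounded open sets $O_{i-1}\ni z_{i-1}$ with
\[
\overline{O_{i-1}}\subset\{\Sigma\ne0\},\qquad\Psi_i(\overline{O_{i-1}})\subset O_i .
\]
Finitely many of the sets $O_0$ cover $\cC$. Let $\cG_\infty$ be the union of the sets $O_0,\dots,O_{m-1}$ of these finitely many chains. Then $\cC\subset\cG_\infty$. Moreover $\overline{\cG_\infty}$ is a finite union of compact sets, each of which is mapped into $\cG_\infty$ by a single limit step.

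By Lemma \ref{limit}, $\cG=D_\lambda\cG_\infty$ satisfies ii) for large $\lambda$. On $\overline\cG$ we have $|\sigma|\ge c\lambda^{p-1}$, while $X$ stays in a compact set independent of $\lambda$. This gives i) for large $\lambda$. Finally, iii) holds with $\sigma_*=\lambda^{p-1}\Sigma_*$ once $\lambda$ is large.
\end{proof}

\section{From geometric structure to weak solutions}

The following is a geometric form of the analytic perturbation property of \cite{CFG}. The Baire category argument that uses it follows \cite{Kirchheim,DS}.

\begin{Def}\label{PP}
A bounded open set $\cV\subset\cZ$ has the \emph{perturbation property} with constant $c>0$ if every $z\in\cV$ can be written as $z=\mu z_++(1-\mu)z_-$, where $0<\mu<1$, $[z_-,z_+]\subset\cV$ is a $\Lambda$-segment, and
\[
|z_+-z_-|\ge c,\qquad\mu(1-\mu)\ge c\,\dist(z,K).
\]
\end{Def}

\begin{lemma}\label{V}
Every compact set $\cC_0\subset\cZ$ is contained in a set with the perturbation property.
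\end{lemma}

\begin{proof}
Take $\cG$ and $e$ from Proposition \ref{trap}, and let
\[
\cV_1=\{\Phi_{n,-\theta}(z'):\ z'\in\cG,\ |n|=1,\ 0\le\theta<1\}.
\]
This is the union of the segments $[z',L_n(z'))$. It is bounded. It is open because each $\Phi_{n,-\theta}$ is a homeomorphism.

We claim that every $z\in\cV_1$ has such a representation with $\theta\ge\theta_1$, for a fixed $\theta_1>0$. By ii) and compactness, there are a neighbourhood $\mathcal N$ of $\overline\cG$ and finitely many steps $\Phi_{n_i,s_i}$ such that each point of $\mathcal N$ is sent into $\cG$ by one of them. So each point of $\mathcal N$ has a representation with $\theta=s_i/(1+s_i)$. On the other hand, $\Phi_{n,-\theta}(\cG)\subset\mathcal N$ for small $\theta$, uniformly in $n$. This proves the claim.

Given $z=\Phi_{n,-\theta}(z')$ with $\theta\ge\theta_1$, set $\theta'=(1+\theta)/2$, $z_-=z'$ and $z_+=\Phi_{n,-\theta'}(z')$. Then
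\[
\mu=\frac{\theta}{\theta'}\ge\theta_1,\qquad 1-\mu\ge\frac{1-\theta}2,\qquad |z_+-z_-|\ge\frac12\dist(\cG,K).
\]
Also $\dist(z,K)\le|z-L_n(z')|\le C(1-\theta)$. Thus $\cV_1$ has the perturbation property.

By iii), there are a bounded open set $O\supset\cC_0$ and $\eta\in(0,1)$ such that $O+se\subset\cG$ whenever $1-\eta\le|s|\le1$. Put
\[
\cV=\cV_1\cup\bigcup_{|s|<1}(O+se).
\]
A point of $\cV\setminus\cV_1$ has the form $z'+se$ with $z'\in O$ and $|s|<1-\eta$. For it we take $z_\pm=z'\pm e$. These two states are $n$-connected for any eigenvector $n$ of $\sigma_*$, and both weights exceed $\eta/2$.
\end{proof}

Let $u_0$ be a $C^1$ diffeomorphism defined near $\overline\Omega$, with $\det Du_0=1$. Put $\Omega'=u_0(\Omega)$ and $\psi_0=u_0^{-1}$, and let $\sigma_0\in C(\overline{\Omega'};\mathbb S)$. Fix a set $\cV$ with the perturbation property that contains the range of $(D\psi_0,\sigma_0^\circ)$ on $\overline{\Omega'}$.

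\begin{Def}[The space of subsolutions]
$\cX_0$ is the set of pairs $(g,\tau)$ such that:
\begin{itemize}
\item[(I)] $g$ is a smooth volume preserving diffeomorphism of $\R^d$, equal to the identity outside a compact subset of $\Omega'$;
\item[(II)] $\tau\in C_c^\infty(\Omega';\mathbb S)$ and $\dv\tau=0$;
\item[(III)] the \emph{state} $z=\big(D(\psi_0\circ g),(\sigma_0+\tau)^\circ\big)$ takes values in $\cV$.
\end{itemize}
\end{Def}

Note that $(\mathrm{id},0)\in\cX_0$. By (III), $Dg$ and $\tau^\circ$ are uniformly bounded on $\cX_0$. Since $\det Dg=1$, so is $Dg^{-1}$. Moreover $\Delta\tr\tau=-d\,\dv\dv\tau^\circ$ in $\R^d$. The Calder\'on--Zygmund inequality therefore gives
\begin{equation}\label{CZ}
\|\tau\|_{L^r}\le C_r\|\tau^\circ\|_{L^r}\le C_r',\qquad1<r<\infty .
\end{equation}

Let $\cX$ be the closure of $\cX_0$ under uniform convergence of $g$ and weak $L^2$ convergence of $\tau$. It is a compact metrizable space. For $(g,\tau)\in\cX$, the map $g$ is bi-Lipschitz and volume preserving, and it is the identity outside $\Omega'$. The field $\tau$ lies in every $L^r$, vanishes outside $\Omega'$, and is divergence free in $\R^d$. The state $z$ is uniformly bounded, and it depends continuously on $(g,\tau)$ in the weak topology of $L^2(\Omega')$.

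\begin{lemma}[Perturbation Lemma]\label{perturb}
Let $(g,\tau)\in\cX_0$ have state $z$.
\begin{itemize}
\item[a)] For each ball $B\subset\Omega'$, $(g,\tau)$ is a limit of elements of $\cX_0$ whose states have oscillation at least $c/2$ on $B$.
\item[b)] $(g,\tau)$ is a limit of elements of $\cX_0$ whose states $z_j$ satisfy
\[
\liminf_j\int_{\Omega'}|z_j-z|^2\ge\frac{c^3}{16}\int_{\Omega'}\dist(z,K).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $y_0\in\Omega'$ and write $z=(X,\sigma)$. Decompose $z(y_0)=\mu z_++(1-\mu)z_-$ as in Definition \ref{PP}. Then
\[
z_+-z_-=\big(X(y_0)\,v\otimes n,\ A^\circ\big),\qquad v\perp n,\quad A\in\mathbb S,\quad An=0 .
\]
Choose a smooth periodic $h$ with mean zero and range $[-\mu,1-\mu]$, such that the mean of $h^2$ is at least $\mu(1-\mu)/2$. Let $B'$ be a small ball centred at $y_0$. Let $\chi\in C_c^\infty(B';[0,1])$ equal $1$ on the concentric ball of half the measure.

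With $\gamma_j,\tau_j$ from Lemma \ref{waves}, the pairs $(g\circ\gamma_j,\tau+\tau_j)$ converge to $(g,\tau)$. Their states are
\[
z_j(y)=z(y)+\chi(y)h(jn\cdot y)\big(X(y)\,v\otimes n,\ A^\circ\big)+o(1),
\]
uniformly in $y$, and $z_j=z$ outside $B'$. If $B'$ is small and $j$ is large, then on $B'$ the state $z_j$ is as close as we wish to the compact segment $[z_-,z_+]\subset\cV$. So these pairs belong to $\cX_0$. The state $z_j$ also comes close to both $z_+$ and $z_-$, which proves a).

For small $B'$ we have in addition
\[
\liminf_j\int_{B'}|z_j-z|^2\ge\frac{|B'|}8\,\mu(1-\mu)|z_+-z_-|^2\ge\frac{c^3}8|B'|\dist(z(y_0),K).
\]
By Vitali's theorem and the continuity of $z$, there are finitely many disjoint balls $B_i'$ of this kind, with centres $y_i$, such that
\[
\sum_i|B_i'|\dist(z(y_i),K)\ge\frac12\int_{\Omega'}\dist(z,K).
\]
Perturbing in all of them gives b).
\end{proof}

\begin{lemma}\label{baire}
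For a residual set of elements of $\cX$, the state lies in $K$ a.e. and has oscillation larger than $c/4$ on every ball in $\Omega'$.
\end{lemma}

\begin{proof}
The functional $\int_{\Omega'}|z|^2$ is bounded and lower semicontinuous on $\cX$. Hence it is continuous at a residual set of points. Fix such a point, with state $z$. The states of any sequence converging to this point converge to $z$ strongly in $L^2$.

Take elements of $\cX_0$ converging to the point, with states $z_j$. By Lemma \ref{perturb} b) there is a second such sequence, with states $z_j'$, for which
\[
\int|z_j'-z_j|^2\ge\frac{c^3}{16}\int\dist(z_j,K)-\frac1j .
\]
Both $z_j$ and $z_j'$ converge strongly to $z$. Hence $\int\dist(z,K)=0$.

For a ball $B\subset\Omega'$, the condition that $z$ has oscillation at most $c/4$ on $B$ is convex and closed in $L^2$. It therefore defines a closed subset of $\cX$. This subset has empty interior by Lemma \ref{perturb} a). It remains to let $B$ run through a countable base of $\Omega'$.
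\end{proof}

\begin{theorem}\label{main}
Let $d\ge2$, let $W$ be given by \eqref{ogden}, and let $\Omega\subset\R^d$ be bounded and open. Let $u_0$ be a $C^1$ diffeomorphism defined near $\overline\Omega$ with $\det Du_0=1$. Then there are traction free weak solutions $(u_j,q_j)$ of \eqref{EL}, with pairwise distinct $u_j$, such that:
\begin{enumerate}
\item the maps $u_j:\overline\Omega\to u_0(\overline\Omega)$ are uniformly bi-Lipschitz homeomorphisms;
\item $u_j=u_0$ on $\partial\Omega$, and $u_j\to u_0$ uniformly;
\item the pressures $q_j$ are bounded in $L^r(\Omega)$ for every $r<\infty$;
\item there is $\delta>0$ such that $Du_j$ has oscillation at least $\delta$ on every ball in $\Omega$. In particular, $u_j$ is $C^1$ on no open subset of $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\sigma_0=0$. The residual set of Lemma \ref{baire} is dense in $\cX$. It does not contain $(\mathrm{id},0)$, whose state is continuous. So it contains a sequence of distinct elements $(g_j,\tau_j)\to(\mathrm{id},0)$. Put $u_j=g_j^{-1}\circ u_0$. Properties (1) and (2) are then clear.

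We apply Proposition \ref{tartar} with $\sigma=\tau_j$. It gives $q_j$ such that $(u_j,q_j)$ is a traction free weak solution, and \eqref{CZ} gives (3).

The state is a Lipschitz function of its first component $X$ on bounded subsets of $K$. Hence $D(u_j^{-1})$ has oscillation bounded below on every ball, and (4) follows by inversion.

Finally, $u_j$ determines $\tau_j^\circ$ through the constraint. It then determines $\tau_j$, by the equation for $\tr\tau_j$. So the maps $u_j$ are distinct.
\end{proof}

\begin{remark}
Let $u_0=\mathrm{id}$ and let $\Omega$ be a ball. Extend $u_j$ by the identity, and extend $q_j$ by the constant $q_*$ with $T(I)=q_*I$. We obtain bi-Lipschitz equilibria in $\R^d$ that are undeformed and stress free outside $\Omega$, and nowhere $C^1$ inside.
\end{remark}

\begin{remark}
For a general $\sigma_0$, the same proof gives deformations with properties (1)--(4) whose Cauchy stresses $\sigma_j$ satisfy
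\[
\int_{\Omega'}(\sigma_j-\sigma_0):D\varphi\,dy=0\qquad\text{for all }\varphi\in C^\infty(\R^d;\R^d).
\]
They carry the same body force and the same boundary traction as $\sigma_0$. Thus the boundary displacement and any such balanced system of loads can be prescribed at the same time.
\end{remark}

\begin{remark}
We do not claim that the pressure is bounded. Nor do we claim that the solutions minimize the energy or satisfy the energy-momentum equations.
\end{remark}

We end this section by showing that one step is never enough, which is the reason for Section 4.

\begin{Prop}\label{nostar}
If $z$ is a convex combination of points of $K$ that are joined to $z$ by $\Lambda$-segments, then all these points equal $z$. In particular there are no degenerate $T4$ configurations in the sense of \cite{CFG}.
\end{Prop}

\begin{proof}
Let $z=(X,\sigma)=\sum\mu_iL_{n_i}(z)$ with $\mu_i>0$, and let $a_i$ be the vectors of Lemma \ref{rays}. Comparing first components gives $\sum\mu_i\,a_i\otimes n_i=0$. By strict convexity, $a_i\cdot(\sigma-T(X^{-1}))n_i>0$ unless $a_i=0$. The weighted sum of these numbers is zero, so every $a_i$ vanishes.
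\end{proof}

\section{A compressible material}

In this section $d=2$ and
\[
W(F)=\tfrac12|F|^2-\log\det F .
\]
This energy is strictly polyconvex, frame indifferent and isotropic. It is stress free at the identity and blows up as $\det F\to0$. Under strong compression it behaves like the incompressible neo-Hookean energy, with the density in the role of the pressure.

\begin{theorem}\label{compressible}
Let $\Omega\subset\R^2$ be bounded and open, and let $\kappa>0$ be small enough. There are infinitely many Lipschitz homeomorphisms $u:\overline\Omega\to\kappa\overline\Omega$ such that:
\begin{enumerate}
\item $u(x)=\kappa x$ on $\partial\Omega$, and $\det Du>0$ a.e.;
\item $W(Du)$ and $DW(Du)$ lie in $L^r(\Omega)$ for all $r<\infty$;
\item $\dv DW(Du)=0$ in the sense of distributions;
\item $u$ is $C^1$ on no open subset of $\Omega$.
\end{enumerate}
\end{theorem}

The map $(u(x_1,x_2),x_3)$ is then an equilibrium for the same energy in three dimensions.

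\begin{proof}
The states are now pairs $(X,\sigma)$ with $\det X>0$ and $\sigma\in\mathbb S$. In the definition of $n$-connected states we require $(\sigma_+-\sigma_-)n=0$. Put
\[
\rho=\det X,\qquad Y=\rho^{-1/2}X,\qquad G=(Y^TY)^{-1},\qquad R=\sigma-G+\rho I .
\]
The Cauchy stress of $F=X^{-1}$ is $G-\rho I$, so the constraint set is $K=\{R=0\}$. We use $(Y,R,\rho)$ as coordinates. Note that $\rho$ is affine on $\Lambda$-segments.

\emph{Step 1: rays.} Let $t\perp n$ be a unit vector. Write $\beta=n\cdot Gn$, $R_{nn}=n\cdot Rn$ and $R_{tn}=t\cdot Rn$. We have $\beta=|Yt|^2$ and $t\cdot Gn=-Yt\cdot Yn$. It follows that the point of $K$ with first component $X(I+(\eta n-at)\otimes n)$ is $n$-connected to $(X,\sigma)$ exactly when
\[
R_{nn}=-\rho\eta-\frac{\beta\eta}{1+\eta},\qquad R_{tn}=\frac{a\beta}{1+\eta}.
\]
These equations have a unique solution with $\eta>-1$. This defines $L_n$, and it defines $\Phi_{n,s}$ on the open set where $s\eta<1$.

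Let $\rho\to\infty$ with $(Y,R)$ in a compact set. Then $\rho\eta\to-R_{nn}$ and $a\to a_\infty=R_{tn}/\beta$, uniformly in $n$. Denote by $(Y_s,R_s,\rho_s)$ the coordinates of $\Phi_{n,s}(X,\sigma)$. Since $R+G=\sigma+\rho I$ is affine along the ray, we find
\begin{equation}\label{complimit}
\begin{gathered}
Y_s\to Y(I+sa_\infty\,t\otimes n),\qquad\rho_s-\rho\to sR_{nn},\\
R_s\to(1+s)R-s(1+s)\beta a_\infty^2\,t\otimes t .
\end{gathered}
\end{equation}

\emph{Step 2: a trapping set.} In the limit map \eqref{complimit} for $(Y,R)$, put $R=\lambda\Sigma$ and $s=\e/\lambda$, and let $\lambda\to\infty$. We obtain
\[
(Y,\Sigma)\mapsto\big(Y(I+\e b\otimes n),\ \Sigma-\e\beta\,b\otimes b\big),\qquad b=\frac{t\cdot\Sigma n}{\beta}\,t .
\]
This is $\Psi_{n,\e}$ for $p=2$, $c_+=1$, $c_-=0$, except that no traceless part is taken. There is one more limit step. Near a simple $\Sigma$ we may take for $n$ an eigenvector depending continuously on $\Sigma$. Then $a_\infty=0$, and \eqref{complimit} gives $(Y,\Sigma)\mapsto(Y,(1+s)\Sigma)$ for every $\lambda$.

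Define $\leadsto$ with both kinds of limit steps, allowing only chains along which $\Sigma$ is positive definite. For simple positive definite $\Sigma$, Lemma \ref{strain} holds with the same proof.

Lemma \ref{stress} holds for a ball $\mathbb B\subset\mathbb S$ of such matrices. Indeed, at the closest point $\Sigma$, with $A=\Sigma-\Sigma_*$, the steps of the first kind give $t\cdot At\le0$ for all $t$. Those of the second kind give $A:\Sigma\ge0$. As $\Sigma$ is positive definite, $A=0$.

We now apply the covering argument of Proposition \ref{trap} to $Q\times\mathbb B$ and fix a large $\lambda$. This yields an open set $\cG'$ of pairs $(Y,R)$, containing a point $(I,R_*)$, whose closure is compact and has $R$ positive definite. This closure is a finite union of compact sets, each of which is mapped into $\cG'$ by one of the limit maps \eqref{complimit} with $s>0$. On these compact sets $sR_{nn}\ge3c_1$ for some $c_1>0$.

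Take $\rho_0$ large and put
\[
\cG=\{(Y,R)\in\cG',\ \rho>\rho_0\}.
\]
Consider the states with $(Y,R)$ in a small fixed neighbourhood of $\overline{\cG'}$ and $\rho>\rho_0-c_1$. By \eqref{complimit}, each of them is sent into $\cG$ by a step, with $s$ in a fixed finite set of positive numbers.

\emph{Step 3: the perturbation property.} Let $\cV$ be the union of the segments $[z',L_n(z'))$ with $z'\in\cG$ and $|n|=1$. As before, $\cV$ is open. By Step 1, the coordinates $(Y,R)$ are bounded on $\cV$, and $\rho\ge\rho_0/2$ there. Along these segments $(Y,R,\rho)$ are uniformly Lipschitz functions of the parameter $\theta\in[0,1]$. In particular $|R|\le C(1-\theta)$. Also, the change of $\rho$ along a segment is $|\rho\eta|$, which is bounded below because $R$ is uniformly positive definite on $\cG'$.

The first part of the proof of Lemma \ref{V} therefore applies. Each point of $\cV$ splits along a $\Lambda$-segment in $\cV$ with
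\[
|\rho_+-\rho_-|\ge c,\qquad\mu(1-\mu)\ge c\,|R| .
\]

\emph{Step 4: Baire category.} Let $\kappa^{-2}>\rho_0$ and $\Omega'=\kappa\Omega$. Put $\psi_0(y)=y/\kappa$ and $\sigma_0=R_*+(1-\kappa^{-2})I$, so that $(D\psi_0,\sigma_0)\in\cG$. Define $\cX_0$ as before, with two changes: $g$ need not preserve volume, and the state is $(\kappa^{-1}Dg,\sigma_0+\tau)$.

The traceless part $\sigma^\circ=(R+G)^\circ$ is bounded on $\cV$. So \eqref{CZ} bounds $\sigma$ in every $L^r$. It then bounds $\rho=\frac12\tr(R+G-\sigma)$ and $X=\rho^{1/2}Y$ as well. Moreover $X^{-1}$ is uniformly bounded. Hence the closure $\cX$ is again compact. For each of its elements, $g$ is a homeomorphism of class $W^{1,r}_{\mathrm{loc}}$ for all $r$, with Lipschitz inverse. By the weak continuity of the determinant, the triple $z=(X,\sigma,\rho)$ depends weakly continuously on $(g,\tau)$.

In Lemma \ref{waves} we now allow $v\cdot n\ne0$ and take
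\[
\gamma_j(y)=y+j^{-1}\chi(y)H'(jn\cdot y)\,v .
\]
For the segments in question, $1+\chi h\,v\cdot n$ is a ratio of two values of $\rho$ on the segment, so it is bounded away from zero. Thus for large $j$ the map $\gamma_j$ is a proper local diffeomorphism of $\R^2$, and hence a diffeomorphism.

The proofs of Lemmas \ref{perturb} and \ref{baire} now apply to the triple $z$. One replaces $\dist(z,K)$ by the bounded function $|R|$, and the oscillation of $z$ by that of $\rho$. We get infinitely many elements of $\cX$ with $R=0$ a.e., for which $\rho$ has oscillation larger than $c/4$ on every ball. Their components $g$ are distinct, since $g$ determines $\sigma$.

For each of them let $\psi=g/\kappa$ and $u=\psi^{-1}$. Then $u$ is Lipschitz and (1) holds. Since $dx=\rho\,dy$ and $DW(Du)\circ\psi=\rho^{-1}\sigma X^T$, the $L^r$ bounds give (2). For $\zeta\in C_c^\infty(\Omega;\R^2)$, the map $\zeta\circ\psi$ lies in $W^{1,2}$ and has compact support. Therefore
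\[
\int_\Omega DW(Du):D\zeta\,dx=\int_{\Omega'}\sigma:D(\zeta\circ\psi)\,dy=0,
\]
which is (3). If $u$ were $C^1$ on an open set, then $\rho=1/(\det Du)\circ\psi$ would be continuous on some ball. This contradicts the oscillation bound and proves (4).
\end{proof}

\end{document}
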